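\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CR}{\mathcal R}
\newcommand{\CL}{\mathcal L}
\newcommand{\CA}{\mathcal A}
\newcommand{\CU}{\mathcal U}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Two or infinitely many closed orbits for Lipschitz contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth Reeb flow on a closed connected three-manifold has either two or infinitely many simple closed orbits. We prove this alternative for contact forms which are only Lipschitz, on every rational homology three-sphere, with orbits understood in the sense of Filippov. In particular, it holds for the closed characteristics of Lipschitz, or $C^1$, star-shaped hypersurfaces in $\R^4$. At this regularity there need not be a flow or a return map. The proof relies instead on holomorphic curves of small action and on the Thurston norm.
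\end{abstract}

\maketitle

\section{Introduction}

Consider the ellipsoid $\{\pi|z_1|^2/a+\pi|z_2|^2/b=1\}\subset\C^2$. Its Reeb flow rotates the two coordinates with periods $a$ and $b$. When $a/b$ is rational every orbit is closed. When $a/b$ is irrational only two orbits are closed, the circles in the coordinate axes, and they form a Hopf link. Hofer, Wysocki and Zehnder conjectured in \cite{hwz4} that the number of simple closed orbits is two or infinite on every smooth star-shaped hypersurface in $\R^4$. This is now known in much greater generality.

\begin{thm}[\cite{cghhl,cge,ll}]\label{smooth}
Every smooth contact form on a closed connected three-manifold has either two or infinitely many simple closed Reeb orbits.
\end{thm}

The strictly convex case was settled in \cite{hwz3}, and nondegenerate forms were treated in \cite{hwz4,cghp,cdr}. Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{cghhl} removed the nondegeneracy assumption when the first Chern class is torsion. The general case is due to Cristofaro-Gardiner and Edtmair \cite{cge} and to Lin and Liu \cite{ll}.

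The model for these results, Franks' theorem on area preserving maps of the sphere \cite{fr}, requires no differentiability. It is natural to ask whether Theorem \ref{smooth} does. A Reeb vector field involves one derivative of the form, so the question concerns forms of class $C^1$ or Lipschitz. Closed characteristics at this regularity go back to Clarke \cite{cl}, and Reeb dynamics on Lipschitz hypersurfaces was recently studied in \cite{lip}. The proofs of Theorem \ref{smooth} known to us end by applying a theorem of surface dynamics to a return map, and here there may be no such map. Approximation alone does not help, since the infinitely many closed orbits of a nearby smooth form may become very long or collapse onto a few curves.

By a \emph{Lipschitz contact form} we mean a form $\lambda=\lambda_0/h$, where $\lambda_0$ is a smooth contact form and $h$ is a positive Lipschitz function. Its Reeb vector field is bounded, and is defined wherever $h$ is differentiable. Let $\CR(x)$ be the convex hull of its limiting values at $x$. Following Filippov \cite{fi}, a \emph{closed orbit} of $\lambda$ is a periodic Lipschitz curve with $\dot\gamma(t)\in\CR(\gamma(t))$ for almost every $t$. It is \emph{prime} when taken with its least period, and orbits which differ by a time shift are identified. We prove the following.

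\begin{thm}\label{main}
Every Lipschitz contact form on a rational homology three-sphere $Y$ has either two or infinitely many prime closed orbits. If there are exactly two, then $Y$ is $S^3$ or a lens space, the orbits are the cores of a genus one Heegaard splitting, and the ratio of their periods is irrational.
\end{thm}

\begin{cor}\label{star}
Let $\Sigma\subset\R^4$ be the radial graph of a positive Lipschitz function on $S^3$. Then either $\Sigma$ carries infinitely many prime closed characteristics, or it carries exactly two and they form a Hopf link.
\end{cor}

Closed characteristics here are the closed orbits of the standard Liouville form on $\Sigma$. They are the usual ones when $\Sigma$ is $C^1$, and those of Clarke when $\Sigma$ is convex (Section \ref{orbits}). To our knowledge the result is new already for star-shaped hypersurfaces of class $C^1$.

\begin{rem}
If trajectories are unique, for instance if $h$ is $C^{1,1}$, then prime closed orbits are embedded and disjoint, and the count is the usual one. In general two closed orbits may meet. Their concatenations then give infinitely many prime orbits, and we do not claim that infinitely many distinct images occur in that case. Thus the content of Theorem \ref{main} is that the closed orbits never form a finite link other than the one described. We do not treat manifolds with positive first Betti number.
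\end{rem}

\subsection{On the proof of Theorem \ref{main}}
Suppose that the closed orbits form a finite link, with exterior $M$. The short orbits of a smooth approximation then lie in tubes around this link, where we have no control over them. We first produce on the order of $d^2$ holomorphic curves whose total action is at most $d$ and whose average topological complexity is bounded independently of the approximation. Curves of small action and bounded topology play a central role in \cite{cghhl,cgp,pr}. As in \cite{cdr}, which builds on a construction of Fried \cite{fried}, we convert the curves into surfaces transverse to the flow.

The main step is to show that these surfaces minimize the Thurston norm in the complement of the short orbits. The norm of $M$ is then additive along our curves. Its total is $O(d)$, so it vanishes on most of them. Unless $M=T^2\times[0,1]$, the corresponding surfaces fall into finitely many homology classes relative to the tubes. This is incompatible with their actions being small and positive.

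\section{Background, definitions and conventions}

Throughout, $Y$ is a rational homology three-sphere, embedded in some Euclidean space, and $\xi=\ker\lambda_0$.

\subsection{Orbits of Lipschitz contact forms}\label{orbits}
For a function $g$, let $X_g$ be the contact vector field with $\lambda_0(X_g)=g$. It depends linearly on the $1$-jet of $g$, and for $g>0$ it is the Reeb vector field of $\lambda_0/g$.

Fix $\lambda=\lambda_0/h$. The sets $\CR(x)$ are compact, convex, uniformly bounded and upper semicontinuous in $x$, and $\lambda=1$ on them. Hence every point has a neighborhood with a smooth coordinate function $\ell$ such that
\begin{equation}\label{ell}
d\ell\geq 1\quad\text{on }\CR .
\end{equation}
A sequence of smooth forms $\lambda_j=\lambda_0/h_j$, with Reeb vector fields $R_j$, is \emph{admissible} if $h_j\to h$ uniformly and $\operatorname{dist}(R_j(x_j),\CR(x))\to0$ whenever $x_j\to x$. This property survives $C^1$-small changes of the $h_j$ of size tending to zero.

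\begin{lem}\label{limit}
Let $\lambda_j$ be admissible.
\begin{itemize}
\item[(i)] For large $j$, the periods of the closed orbits of $R_j$ are bounded below by a constant $T_0>0$ which depends only on $\lambda$.
\item[(ii)] Let $x_j\colon\R/\tau_j\Z\to Y$ be smooth loops with $\tau_j$ bounded and $\int|\dot x_j-R_j(x_j)|\,dt=o(\tau_j)$. Then a subsequence converges uniformly, together with the periods, to a closed orbit of $\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
For large $j$ the $R_j$ are bounded in terms of $\lambda$, and $d\ell(R_j)\geq1/2$. A loop as in (ii) with small $\tau_j$ lies in a chart as in \eqref{ell}, and there $0=\int d\ell(\dot x_j)\geq\tau_j/2-o(\tau_j)$, which is absurd. This proves (i) and bounds the $\tau_j$ from below. The $x_j$ are equicontinuous, so a subsequence converges uniformly, and its derivatives converge weakly in $L^1$. The weak limit lies in $\CR$ almost everywhere, by convexity and upper semicontinuity.
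\end{proof}

\begin{lem}\label{link}
If $\lambda$ has finitely many prime closed orbits, then they are embedded and pairwise disjoint, and they form a tame link.
\end{lem}

\begin{proof}
Let $x,y\colon\R\to Y$ be closed orbits with periods $T_x,T_y$ and with $x(0)=y(0)$. We claim that $x=y$. There is a prime orbit $p$ such that, for infinitely many $n$, the concatenation of $n$ copies of $y$ and one copy of $x$ extends periodically to a time shift $p_n$ of $p$. Since $p_n=y$ on $[0,nT_y]$, compactness shows that $y$ is itself a time shift of $p$. For large $n$ the maps $p_n$ and $y$ agree on a full period of $p$, so $p_n=y$. It follows that $x=y$ on $[0,T_x]$ and that $T_x$ is a period of $y$. This proves the claim.

Applying the claim to two prime orbits through one point, and to the two loops of a prime orbit at a double point, gives the first assertion. By \eqref{ell} each orbit is locally a graph over a coordinate axis. So the link is locally tame, and hence tame \cite{bi}.
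\end{proof}

To relate this to hypersurfaces, write $\Sigma=\{H=1\}\subset\C^2$ with $H$ homogeneous of degree two. Radial projection identifies the Liouville form on $\Sigma$ with $\lambda_0/h$, where $h=H|_{S^3}$ and $\lambda_0$ is standard. It takes $i\nabla H$ to $X_h$, and hence $i\,\partial H$ to $\CR$, where $\partial H$ is the generalized gradient. For $H$ of class $C^1$ we therefore obtain the usual closed characteristics.

If $H$ is convex, a closed orbit lifts to a loop in $\Sigma$ with $\dot x=i\eta+cx$ and $\eta\in\partial H(x)$. Since $\eta$ supports $\Sigma$ at $x$, we have $0=\langle\eta,\dot x\rangle=2c$ almost everywhere. So the closed orbits are exactly the periodic solutions of $\dot x\in i\,\partial H(x)$ on $\Sigma$.

\subsection{Linking numbers}
Consider a smooth Reeb flow $\phi_t$ on $Y$. An \emph{orbit set} is a finite sum of simple closed orbits with positive integer coefficients. Its \emph{action} $\CA$ is the corresponding sum of periods, and we extend $\CA$ linearly. For simple orbits $\gamma\neq\gamma'$ put
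\[
Q(\gamma,\gamma')=\lk(\gamma,\gamma'),\qquad Q(\gamma,\gamma)=\lk(\gamma,\gamma^\tau)+\rho_\tau(\gamma).
\]
Here $\tau$ is a trivialization of $\xi|_\gamma$, $\gamma^\tau$ is the corresponding push-off, and $\rho_\tau$ is the rotation number of the linearized flow. The sum does not depend on $\tau$. We extend $Q$ bilinearly. Estimates of the following kind are standard; compare \cite{ci}.

\begin{lem}\label{bounded}
For a fixed smooth Reeb flow there is a constant $C$ such that $|Q(\alpha,\alpha')|\leq C\CA(\alpha)\CA(\alpha')$ for all orbit sets $\alpha,\alpha'$.
\end{lem}

\begin{proof}
The real oriented blow-up of $Y\times Y$ along the diagonal carries a closed $2$-form $\Omega$, smooth up to the boundary, whose integral over a product of disjoint knots is their linking number \cite{kt}. The vector field $(R,R)$ is tangent to the diagonal, so it lifts smoothly to the blow-up. The paths $t\mapsto(x,\phi_t(y))$, $0\leq t\leq1$, have uniformly bounded length there, because in a flow box the difference of the two points moves along a line. So the integral of $\Omega$ over a product of disjoint orbit segments of lengths $T$ and $T'$ is at most $CT(T'+1)$ in absolute value. As periods are bounded below, this settles the case of distinct orbits.

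For the diagonal terms, take a nearby orbit which follows $\gamma$ for $n$ periods, and close it by a short transverse arc winding less than once around $\gamma$. The resulting knot has linking number $nQ(\gamma,\gamma)+O(1)$ with $\gamma$, and the arc contributes $O(1)$ to the integral. Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{Holomorphic curves}
By a \emph{curve} we mean a nonconstant, finite energy, punctured holomorphic curve with connected domain. Its target is a completed exact cobordism, diffeomorphic to $\R\times Y$, between nondegenerate contact forms. We write $\beta_\pm(u)$ for the orbit sets at the ends of $u$, and $\chi(u)$ for the Euler characteristic of the punctured domain. The \emph{action} of $u$ is $E(u)=\CA(\beta_+)-\CA(\beta_-)\geq0$.

In a symplectization, with coordinate $s\in\R$, we always take $J$ translation invariant, with $J\partial_s=R$ and $J\xi=\xi$. There we set $\partial u=\beta_+-\beta_-$. We call $u$ \emph{nontrivial} if $E(u)>0$, and we say that $u$ \emph{passes over} $z\in Y$ if it meets $\R\times\{z\}$. Let $\pi$ be the projection to $\xi$ along $\partial_s$ and $R$. If $u$ is nontrivial, then $\pi\circ du$ has finitely many zeros, all of positive index. Moreover, each end approaches its orbit along an eigenfunction of the asymptotic operator with nonzero eigenvalue \cite{hwz1,hwz2}.

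For two curves in the same cobordism put
\[
\langle u,u'\rangle=Q\big(\beta_+(u),\beta_+(u')\big)-Q\big(\beta_-(u),\beta_-(u')\big).
\]
Recall also the normal Chern number
\[
c_N(u)=c_1^\tau(u)-\chi(u)+\sum_{+}w_--\sum_{-}w_+ .
\]
The sums run over the positive and the negative punctures. At an end on the $m$-fold cover of $\gamma$ we have $w_-=\lfloor m\rho_\tau(\gamma)\rfloor$ and $w_+=\lceil m\rho_\tau(\gamma)\rceil$. It satisfies $2c_N(u)\geq\operatorname{ind}(u)-2$; see \cite{we}.

\begin{lem}\label{intersect}
\begin{itemize}
\item[(i)] If $u$ and $u'$ have different images, then their number of intersections, counted with the positive local multiplicities, is at most $\langle u,u'\rangle$.
\item[(ii)] If $u$ is somewhere injective, then $\langle u,u\rangle\geq c_N(u)$.
\end{itemize}
\end{lem}

\begin{proof}
Both statements hold for Siefring's intersection number $u*u'$, by positivity of intersections and the adjunction formula \cite{si,we}. So it suffices to show that $u*u'\leq\langle u,u'\rangle$.

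By definition, $u*u'$ is the relative intersection number plus a correction for each pair of ends of the same sign on the same simple orbit $\gamma$. In $\R\times Y$ the relative intersection number is the difference of the $\tau$-framed linking numbers of the positive and the negative ends. For ends of multiplicities $k$ and $m$, the correction is $\max\{kw_-(\gamma^m),mw_-(\gamma^k)\}\leq km\rho_\tau$ if they are positive. It is $-\min\{kw_+(\gamma^m),mw_+(\gamma^k)\}\leq-km\rho_\tau$ if they are negative.
\end{proof}

Our curves come from the following statement. It is the upper bound in the Weyl law for Hutchings' elementary spectral invariants, combined with their definition.

\begin{thm}[\cite{hu}]\label{exist}
Let $\lambda^+$ be a smooth nondegenerate contact form on $Y$, and let $\lambda^-=c\lambda^+$ with $0<c<1$. There is an $\varepsilon>0$ with the following property for all large $d$. For every cobordism-compatible almost complex structure on the completed part of the symplectization between $\lambda^+$ and $\lambda^-$, and for any $\lceil\varepsilon d^2\rceil$ points in that part, there is a finite collection of curves through these points whose positive ends have total action at most $d$.
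\end{thm}

\subsection{The Thurston norm}
Let $N$ be a compact oriented irreducible three-manifold whose boundary is a union of incompressible tori. We write $\|\cdot\|_N$ for the Thurston seminorm on $H_2(N,\partial N)$ \cite{th}. It is integer valued on integral classes, and is realized by incompressible surfaces without sphere or disc components. We need three facts.

\medskip
\noindent{\bf Splitting:} If $N$ is cut along disjoint incompressible tori, then the norm of a class is the sum of the norms of its restrictions to the pieces \cite[Proposition 3.5]{en}.

\medskip
\noindent{\bf Slopes:} If $N$ has at least two boundary components and is not $T^2\times[0,1]$, then on each boundary torus all essential annuli have the same slope. Indeed, an essential annulus is isotopic into a Seifert piece of the torus decomposition. It is isotopic to a vertical annulus there, unless that piece is $T^2\times[0,1]$ or the twisted $I$-bundle over the Klein bottle \cite[Chapters VI and IX]{ja}. The first exception occurs only if $N=T^2\times[0,1]$, and the second only if $\partial N$ is connected.

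\medskip
\noindent{\bf Coefficients:} Let $\CU$ be the algebra of operators affiliated with the von Neumann algebra of $\pi_1(N)$. Modules over $\CU$ have a dimension which is additive on exact sequences, and $1-g$ is invertible in $\CU$ when $g$ has infinite order \cite[Chapter 8]{lu}. So a loop of infinite order has vanishing homology with coefficients in $\CU$. Likewise, let $S$ be a compact oriented surface in $N$ whose components are $\pi_1$-injective and are not spheres or discs. Then $H_0(S;\CU)=H_2(S;\CU)=0$, and hence $\dim H_1(S;\CU)=-\chi(S)$.

\section{Proof of Theorem \ref{main}}

Let $\lambda$ have finitely many prime closed orbits $\gamma_1,\dots,\gamma_q$, with periods $\mathbf T=(T_1,\dots,T_q)$. By Lemma \ref{link} there are disjoint smooth solid tori $V_i$ having the $\gamma_i$ as topological cores. Let $V$ be their union, and let $M=Y\smallsetminus\operatorname{int}V$. It suffices to show that the $T_i$ generate a nondiscrete subgroup of $\R$, and that $M=T^2\times[0,1]$.

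Fix forms $\lambda^\pm$ as in Theorem \ref{exist} with $\lambda^-<\lambda<\lambda^+$. Decrease $T_0$ so that it also bounds their periods from below. We will fix a large number $d$ and then let $j\to\infty$ along an admissible sequence. Constants denoted by $C$ are independent of $d$ and $j$, and $o(1)$ refers to the limit $j\to\infty$ with $d$ fixed.

\subsection{Useful smooth approximations}
Call a closed orbit \emph{short} if its period is at most $d$.

\begin{lem}\label{approx}
For each $d$ there is an admissible sequence of nondegenerate forms $\lambda_j$ with the following properties for large $j$.
\begin{itemize}
\item[(i)] Every short orbit lies in the interior of some $V_i$, winds $m\geq1$ times around it, and has period $mT_i+o(1)$.
\item[(ii)] Each $V_i$ contains a closed orbit $c_i$ with winding number one and period $T_i+o(1)$.
\item[(iii)] Each simple short orbit $\gamma$, of period $T$, has a neighborhood $U_\gamma$ on which
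\begin{equation}\label{model}
\lambda_j=(1+G)\,d\theta+\tfrac12(x\,dy-y\,dx).
\end{equation}
Here $G=\kappa(x^2+y^2)$ if $\gamma$ is elliptic, and $G=-\kappa xy$ with $\kappa>0$ if $\gamma$ is hyperbolic. The coordinates are taken modulo $(\theta,x,y)\mapsto(\theta+T,\pm x,\pm y)$, with minus signs exactly when $\gamma$ is negative hyperbolic.
\end{itemize}
\end{lem}

\begin{proof}
Mollifying $h$ in charts and patching gives an admissible sequence $h_j$. Mollify $\gamma_i$ as well, and perturb the result to an embedded loop $c_i$. Its velocity is within $o(1)$ of an average of vectors in $\CR$ at nearby points. Reparametrize it so that $\lambda_0(\dot c_i)=h_j(c_i)$.

Since $c_i$ is transverse to $\xi$, there is a function $g$ vanishing on $c_i$ with $X_g=\dot c_i-X_{h_j}$ along $c_i$. Let $r$ be the distance to $c_i$. Choose a cutoff $\psi(r)$ with values in $[0,1]$, equal to $1$ near $r=0$, with very small support and with $r\psi'(r)$ very small. Then
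\[
X_{h_j+\psi g}=X_{h_j}+\psi X_g+O(|g|\,|d\psi|).
\]
On the support of $\psi$ this is within $o(1)$ of a convex combination of $X_{h_j}$ and $\dot c_i$. So the new sequence is still admissible, and $c_i$ is a closed orbit. A $C^1$-small change of $h_j$ vanishing to second order on $c_i$ makes $c_i$ nondegenerate. A generic small perturbation then makes the whole form nondegenerate and preserves (ii).

For (iii), which is the normal form of \cite{bh}, start from a standard contact chart about $\gamma$. In it the form is $f\cdot(d\theta+\frac12(x\,dy-y\,dx))$, with $f=1$ and $df=0$ on $\gamma$. Multiplying $(x,y)$ by $\sqrt f$ gives \eqref{model} with $G=O(x^2+y^2)$. Replace $G$ by its quadratic part in a tiny neighborhood of $\gamma$. After undoing the rescaling, this is an arbitrarily $C^2$-small change of $f$. Done at all simple orbits of period at most $d+1$, it creates no new short orbit. A $\theta$-dependent linear symplectic change of $(x,y)$ brings $G$ to the stated form. A last perturbation, away from the $U_\gamma$, restores the nondegeneracy of the long orbits.

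Finally, (i) follows from Lemma \ref{limit}.
\end{proof}

From now on $d>\max T_i$. We write $R$ and $\phi_t$ for the Reeb vector field and flow of $\lambda_j$, and $\CL$ for the link of its simple short orbits. For an integer combination $v$ of these orbits, let $\mathbf m(v)\in H_1(V)=\Z^q$ be its class. If $v$ is a difference of two orbit sets of action at most $d$, then
\begin{equation}\label{actions}
|\mathbf m(v)|\leq Cd,\qquad \CA(v)=\mathbf T\cdot\mathbf m(v)+o(1).
\end{equation}

\subsection{A long chain of holomorphic curves}

\begin{prop}\label{chain}
Let $d$ and then $j$ be large. Let $J$ be any almost complex structure as above on the symplectization of $\lambda_j$, and let $z\notin\CL$. Then there are nontrivial curves $u_1,\dots,u_n$ and orbit sets $\alpha_0,\dots,\alpha_n$ of action at most $d$ such that:
\begin{itemize}
\item[(i)] $\partial u_k=\alpha_k-\alpha_{k-1}$, $\beta_+(u_k)\leq\alpha_k$ and $\beta_-(u_k)\leq\alpha_{k-1}$;
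\item[(ii)] at least $\varepsilon d^2$ of the $u_k$ pass over $z$;
\item[(iii)] $\sum_k\max\{0,-\chi(u_k)\}\leq Cd^2$;
\item[(iv)] $Q(\alpha_n,\alpha_n)-Q(\alpha_0,\alpha_0)\leq Cd^2$.
\end{itemize}
In particular $\sum_kE(u_k)\leq d$, and some $u_k$ passing over $z$ has $E(u_k)\leq1/(\varepsilon d)$.
\end{prop}

\begin{proof}
The form $\lambda_j$ defines a hypersurface which divides the cobordism from $\lambda^+$ to $\lambda^-$ into an upper and a lower cobordism. Choose generic almost complex structures in their interiors, use $J$ on the neck, and stretch the neck. Place $\lceil\varepsilon d^2\rceil$ points over $z$ in the neck, so that their distances from each other and from the ends of the neck tend to infinity. Theorem \ref{exist} gives curves through these points, which we may take to be somewhere injective.

Let $u$ be one of them, and put $A=\CA(\beta_+(u))\geq T_0$. Some tensor power of $\xi$ is trivial, and in a trivialization of it the linearized flows of $\lambda^\pm$ rotate at bounded speed. Also $u$ has at most $2A/T_0$ ends. Hence $c_N(u)\geq-\chi(u)-CA$. Lemmas \ref{intersect} and \ref{bounded}, the latter applied to the fixed forms $\lambda^\pm$, now give $-\chi(u)\leq CA^2$. So the total Euler characteristic of our curves is at least $-Cd^2$.

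By the compactness theorem \cite{behwz,cm}, a subsequence converges to a holomorphic building. Each of the marked points lies in its own level in the symplectization of $\lambda_j$. The nonconstant component through it is nontrivial, because $z\notin\CL$. List the nontrivial components of all these neck levels from bottom to top as $u_1,\dots,u_n$. Passing them one at a time defines the orbit sets $\alpha_k$. This gives (i) and (ii).

Removing nodes and constant components cannot decrease the total Euler characteristic. The only nonconstant components with $\chi>0$ are planes, and there are at most $d/T_0$ of them, since the actions of all components add up to at most $d$. This proves (iii).

For (iv), write the level in the upper cobordism as $\sum m_cc$, with the $c$ distinct and somewhere injective. Then $\sum m_c\leq d/T_0$. If $c$ meets the region where the almost complex structure is generic, then $\operatorname{ind}(c)\geq0$, and so $\langle c,c\rangle\geq-1$. Otherwise $c$ lies in the positive end, and comparing it with a translate gives $\langle c,c\rangle\geq0$. Also $\langle c,c'\rangle\geq0$ for $c\neq c'$. If $\alpha^+$ is the orbit set of $\lambda^+$ at the top of this level, we obtain
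\[
Q(\alpha^+,\alpha^+)-Q(\alpha_n,\alpha_n)\geq-\sum m_c^2\geq-Cd^2 .
\]
By Lemma \ref{bounded}, $Q(\alpha_n,\alpha_n)\leq Cd^2$. The same argument in the lower cobordism gives $Q(\alpha_0,\alpha_0)\geq-Cd^2$.
\end{proof}

\subsection{A lower bound for the action, and incommensurable periods}
Fix a compatible complex structure $J_0$ on $\xi$, independent of $j$, and a small closed ball $B_0\subset Y\smallsetminus V$ with center $z_0$.

\begin{lem}\label{lower}
For each $d$ there is a $\delta>0$ with the following property for large $j$. Every $J_0$-holomorphic curve $u$ which passes over $z_0$ and has $\CA(\beta_+(u))\leq d$ satisfies $E(u)\geq\delta$.
\end{lem}

\begin{proof}
Suppose that $E=E(u)\to0$ along a subsequence, and translate $u$ so that it passes through $(0,z_0)$. Since the $R_j$ are bounded, the metrics $ds^2+\lambda_j^2+d\lambda_j(\pi\,\cdot,J_0\pi\,\cdot)$ are uniformly equivalent to a fixed one. The monotonicity lemma uses only the form $d(e^s\lambda_j)$ and the isoperimetric inequality \cite{sik}. So the area of $u$ in $[-1,1]\times B_0$ is at least some $c>0$, independent of $j$.

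The area form of $u$ is $ds\wedge\lambda_j+d\lambda_j$. Let $e$ be the unit tangent vector of a regular level curve of $s\circ u$, oriented so that $\lambda_j(e)>0$. Then $\lambda_j(e)=|\nabla s|$, and the two summands have densities $|\nabla s|^2$ and $|\pi e|^2$. By Stokes' theorem, the integral of $\lambda_j$ over a level is at most $d$.

Let $\Gamma_t$ be the union of those circles in the level $t$ whose projections meet $B_0$. The coarea formula and the Cauchy--Schwarz inequality give
\[
\int_{-1}^1\!\int_{\Gamma_t}\lambda_j\,dt\geq c-E,\qquad \int_{-1}^1\!\int_{\Gamma_t}|\pi e|\,dt\leq\sqrt{2dE}.
\]
So one of these circles satisfies $\int|\pi e|=o\big(\int\lambda_j\big)$. Parametrize its projection to $Y$ so that $\lambda_j(\dot x)=1$. Then $\dot x=R_j+\pi\dot x$, and Lemma \ref{limit} produces a closed orbit of $\lambda$ which meets $B_0$. This is impossible.
\end{proof}

\begin{cor}\label{two}
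The periods $T_i$ generate a nondiscrete subgroup of $\R$. In particular, $q\geq2$.
\end{cor}

\begin{proof}
For large $d$ and $j$, Proposition \ref{chain} and Lemma \ref{lower} give a curve with $\delta\leq E(u)\leq1/(\varepsilon d)$. By \eqref{actions}, letting $j\to\infty$ produces an integer vector $\mathbf m$ with $0<\mathbf T\cdot\mathbf m\leq1/(\varepsilon d)$. Now let $d\to\infty$.
\end{proof}

\subsection{Blowing up the short orbits}
Let $N$ be the compact manifold obtained from $Y$ by replacing each orbit of $\CL$ with its torus of normal directions. The flow extends smoothly to $N$, and it is tangent to $\partial N$. Since $H_2(Y)=0$, we may regard $H_2(N,\partial N)\cong H^1(N)$ as a subgroup of $H_1(\CL)$.

A \emph{section} is a compact properly embedded surface $S\subset N$, transverse to $R$ and cooriented by it. Each component $S'$ of a section satisfies
\begin{equation}\label{flux}
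\CA([S'])=\int_{S'}d\lambda_j>0 .
\end{equation}
In particular it has nonempty boundary. Its boundary circles are transverse to the flow, and hence essential in $\partial N$. Let $e\in H^2(N,\partial N)$ be the Euler class of $TN/R$ relative to the outward normal. Then $e([S])=\chi(S)$ for every section.

For a nontrivial curve $u$ with ends on $\CL$, and for $\gamma\subset\CL$, let $\iota(u,\gamma)$ be the number of intersections of $u$ with $\R\times\gamma$, counted with multiplicity. By Lemma \ref{intersect},
\begin{equation}\label{iota}
0\leq\iota(u,\gamma)\leq Q(\partial u,\gamma).
\end{equation}
Puncture $u$ at all these intersections. Its projection to $Y$ then extends to a continuous map of a compact surface into $N$, which represents $\partial u$. A new puncture gives a multiple of a meridian. An end gives the curve of directions of an eigenfunction, which is transverse to the flow on $\partial N$ because the eigenvalue is nonzero.

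Take a vector field on the domain which points towards all the punctures, and apply $\pi\circ du$ to it. Near each puncture the result points towards the orbit, that is, out of $N$. Since the zeros of $\pi\circ du$ are positive, we obtain
\begin{equation}\label{euler}
e(\partial u)\geq\chi(u)-\sum_{\gamma\subset\CL}\iota(u,\gamma).
\end{equation}

The next lemma is a form of the resolution used in \cite{fried,cdr}. We prove it by averaging along the flow.

\begin{lem}\label{section}
Let $Z\subset N$ be the union of the projections of finitely many nontrivial curves with ends on $\CL$, and let $v$ be the sum of their classes. Then $v$ is represented by a section which meets every interior orbit meeting $Z$, and which misses every boundary torus missing $Z$.
\end{lem}

\begin{proof}
Let $\widetilde N\to N$ be the $\Z$-cover determined by $v$, with deck transformation $\Theta$. Off the preimage of $Z$ there is a locally constant integer valued function $\nu$, with $\nu\circ\Theta=\nu+1$, whose increment along a path is its intersection number with the projected curves. Every orbit segment meets $Z$ in a finite set. By positivity of intersections, $\nu$ is nondecreasing along interior orbits, and it increases strictly when they cross $Z$.

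Let $\nu_-(x)$ and $\nu_+(x)$ be the minimum and the maximum of $\nu$ on the ball of radius $r$ about $x$. We claim that, for small $r$,
\begin{equation}\label{mono}
\nu_+(x)\leq\nu_-(\phi_tx)\quad\text{for all }x\text{ and all }t\geq1 .
\end{equation}
Indeed, $\nu$ is constant near $\phi_{t_0}x$ for some $t_0\in(0,1)$, and this constant lies between the values of $\nu$ near $x$ and those near $\phi_tx$. Compactness gives a uniform $r$ for $1\leq t\leq2$, and the general case follows by iteration.

Using a partition of unity, choose a smooth function $g_0$ with $g_0\circ\Theta=g_0+1$ and $\nu_-\leq g_0\leq\nu_+$. For large $\tau$ set $g=\tau^{-1}\int_0^\tau g_0\circ\phi_t\,dt$. Then
\[
Rg=(g_0\circ\phi_\tau-g_0)/\tau\geq0 .
\]
If $Rg(x)=0$, then \eqref{mono} shows that $g_0(\phi_tx)$ is a fixed integer for $1\leq t\leq\tau-1$. So $g(x)$ is within $2\max|Rg_0|/\tau<1/2$ of an integer. Therefore $g^{-1}(1/2)$ is transverse to $R$, and it projects to a section in the class $v$.

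Along an interior orbit which meets $Z$, the function $g$ passes from values at most $k$ to values at least $k+1$, for some integer $k$. So this orbit meets the section. Over a boundary torus which misses $Z$, the function $g$ takes integer values if $r$ is small.
\end{proof}

\subsection{Sections minimize the Thurston norm}

\begin{prop}\label{taut}
For large $d$ and $j$, the manifold $N$ is irreducible with incompressible boundary. If $u_1,\dots,u_n$ are nontrivial $J_0$-holomorphic curves with ends on $\CL$, then
\[
\Big\|\sum\partial u_k\Big\|_N=-\sum e(\partial u_k).
\]
\end{prop}

The proof occupies this subsection. We begin by enlarging the given collection of curves. By Proposition \ref{chain}, a nontrivial curve passes over every point of $Y\smallsetminus\CL$. The set of points whose orbit meets the projection of a given curve is open, by positivity of intersections. So finitely many curves meet every orbit which is not contained in the interior of some $U_\gamma$. Add these curves to the $u_k$, and let $F$ be the section given by Lemma \ref{section} for the enlarged collection.

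\subsubsection{The orbits which miss $F$}
We obtain the picture familiar from broken books \cite{cdr}. If $\gamma$ is elliptic, we may take $U_\gamma$ to be a union of invariant tori with irrational linear flows of the same slope. The outer torus meets $F$. So the class of $F$ is positive on the direction of these flows, and every orbit over $U_\gamma$ meets $F$. If $\gamma$ is hyperbolic, then no orbit other than $\gamma$ stays in $U_\gamma$. Hence every orbit in $N$ which misses $F$ lies in the boundary torus of a hyperbolic orbit.

Consider an interior forward half-orbit which misses $F$. By transversality its limit set misses $F$ too. So the half-orbit lies in a branch of the stable manifold of a hyperbolic $\gamma\subset\CL$, and the closed orbit in $\partial N$ at the end of this branch misses $F$. The branch is then disjoint from $F$ near $\gamma$, and each of its orbits has a last intersection with $F$. These last intersections form an embedded circle in the interior of $F$, which we call a \emph{stable trace}. The part of the branch after the trace is a \emph{stable annulus}. Unstable traces and annuli are defined by reversing time.

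\begin{lem}\label{nodisc}
No trace bounds a disc in $F$.
\end{lem}

\begin{proof}
Suppose that a stable trace of $\gamma$ bounds a disc $D_0\subset F$; the unstable case is symmetric. The union of $D_0$ and the stable annulus is a disc in $N$ bounded by a closed orbit of the flow on $\partial N$. Therefore
\begin{equation}\label{unlinked}
Q(\gamma,\gamma')=0\quad\text{for every }\gamma'\subset\CL,\text{ including }\gamma'=\gamma .
\end{equation}
We will turn $D_0$ into a holomorphic plane, and show that this plane obstructs curves of small action.

\medskip
\noindent{\it Step 1: a transverse disc.}
Points of $D_0$ close to the trace follow the stable annulus into $U_\gamma$, and then cross a diagonal $x=\pm y$. Slide the interior of $D_0$ along the flow, by a time which vanishes outside a thin collar of the trace and equals this crossing time near the trace. The orbit segments used stay close to $\gamma$ and its stable annulus, so they do not return to $D_0$. We get an embedded open disc $D\subset Y\smallsetminus\CL$, transverse to $R$, which near $\gamma$ is a diagonal annulus.

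By Stokes' theorem, the integral of $\lambda_j$ over the circles of this annulus increases towards $\gamma$. So $xy>0$ there, and we may assume that $x=y>0$.

In $U_\gamma$ the field $R$ is parallel to $\partial_\theta-\kappa x\partial_x+\kappa y\partial_y$. Identify $\xi$ with the $(x,y)$-plane by projecting along $R$, and give it the standard complex structure near $\gamma$. Parametrize the annulus by $x=y=e^{-\kappa t}$. The induced complex structure $\mathrm j$ on it satisfies $\mathrm j\partial_t=\partial_\theta$. The function $f(t)$ with $f'=1-\kappa e^{-2\kappa t}$ then solves
\begin{equation}\label{height}
df\circ\mathrm j=-\lambda_j|_D .
\end{equation}

\medskip
\noindent{\it Step 2: a holomorphic plane.}
We extend $\mathrm j$ and $f$ over $D$, by the usual passage from a Liouville structure to a Stein structure on a surface; compare \cite{ce}. Sliding $D$ along the flow by a $C^0$-small compactly supported function $g$ keeps it embedded, and adds $dg$ to $\lambda_j|_D$. So we may assume that the zeros of $\lambda_j|_D$ are generic, and that the form is linear in Darboux coordinates near each of them.

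Up to a linear symplectic change of coordinates, such a linear form is either
\[
p\,x\,dy-(1-p)\,y\,dx\quad\text{with }p\neq0,1,
\]
or the form with $p=1/2$ plus a multiple of $d(x^2+y^2)$. In the second case, cutting off the function $x^2+y^2$ radially near the origin reduces us to $p=1/2$, and creates no new zeros. Near each zero, \eqref{height} is then solved by the standard complex structure and $f=\frac12(px^2+(1-p)y^2)$.

Let $X$ be the Liouville vector field of $\lambda_j|_D$. It points outwards at the end of $D$. It has no closed orbits, since $\lambda_j$ vanishes along its trajectories while $d\lambda_j>0$ on $D$. After a further small perturbation it has no saddle connections either. By the Poincar\'e--Bendixson theorem and \cite{sm}, there is a function $f$ on $D$ with $df(X)>0$ away from the zeros, and we may take it to agree, up to additive constants, with the functions above near the zeros and at the end. Then $df\wedge\lambda_j>0$ away from the zeros, so \eqref{height} defines $\mathrm j$ on all of $D$.

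Transport $\mathrm j$ to $\xi|_D$, and extend it to a compatible complex structure $J$ on $\xi$ which is standard near $\gamma$. The graph of $f$ is a $J$-holomorphic plane $P$, asymptotic to $\gamma$ or to its double cover, with $E(P)\geq T_0$.

\medskip
\noindent{\it Step 3: the contradiction.}
Apply Proposition \ref{chain} to this $J$ and to a point $z\in D$. It gives a curve $u$ passing over $z$ with $E(u)\leq1/(\varepsilon d)<T_0$. After a translation $u$ meets $P$, and it is not a cover of $P$. By Lemma \ref{intersect}, $\langle u,P\rangle\geq1$. But $P$ has no negative ends, so \eqref{unlinked} gives $\langle u,P\rangle=0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{taut}}
Let $W$ be the interior of $N$ cut along $F$, with entrance $F^-$ and exit $F^+$. The stable and unstable annuli are disjoint and properly embedded in $W$. The flow identifies their complement with a product $F_0\times[0,1]$. Here $F_0$ is $F^-$ minus the stable traces, and it is also $F^+$ minus the unstable traces.

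Thus $W$ is a graph of spaces, with the components of $F_0$ as vertex spaces and the annuli as edge spaces. By Lemma \ref{nodisc} the edge groups inject. The surfaces $F^-$ and $F^+$ correspond to the subgraphs with only the stable, respectively unstable, edges. By the standard theory \cite{sw}, the components of $W$ are aspherical and those of $F^\pm$ are $\pi_1$-injective in $W$. Regluing, we find that $N$ is aspherical and that the components of $F$ are $\pi_1$-injective in $N$. In particular, every trace has infinite order in $\pi_1(N)$.

By the Poincar\'e conjecture, $N$ is irreducible. It has at least two boundary tori, by Corollary \ref{two}, so its boundary is incompressible. Consequently no section has a disc component.

We now show that $F$ minimizes the norm, by an $L^2$ argument of the kind found in \cite{fl,he}. The complement of the stable annuli in $W$ retracts to $F^+$ along the flow. These annuli are two-sided and have vanishing $\CU$-homology, so $H_*(W,F^+;\CU)=0$. Similarly $H_*(W,F^-;\CU)=0$.

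The $\Z$-cover of $N$ determined by $[F]$ is a chain of copies of $W$, glued along copies $F_i$ of $F$. Let $F'$ be an incompressible norm-minimizing surface in the class $[F]$. It lifts to a compact surface which separates $F_{-i}$ from $F_i$, for large $i$. The lift divides the region $\Omega$ between these two copies into pieces $\Omega_-$ and $\Omega_+$.

Both $F_{-i}$ and $F_i$ include into $\Omega$ by isomorphisms on $\CU$-homology. So each of $H_1(\Omega_\pm;\CU)$ maps onto $H_1(\Omega;\CU)$. By the Mayer--Vietoris sequence, so does $H_1(F';\CU)$. Comparing dimensions gives $-\chi(F')\geq-\chi(F)$. Hence $\|[F]\|_N=-e([F])$.

Finally, write $[F]=v+v'$, where $v=\sum\partial u_k$ and $v'$ is the class of the added curves. Both classes are represented by sections, so $\|v\|_N\leq-e(v)$ and $\|v'\|_N\leq-e(v')$. The triangle inequality forces equality in both. \qed

\subsection{An assumption and a contradiction}
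By Corollary \ref{two}, it remains to identify $M$. {\bf We assume that $M$ is not $T^2\times[0,1]$ and derive a contradiction.}

Take the curves of Proposition \ref{chain} for $J_0$ and $z_0$. Let $S_k$ be the section given by Lemma \ref{section} for the single curve $u_k$. Proposition \ref{taut} says that $\|\sum\partial u_k\|_N=-\sum\chi(S_k)$. So every component of every $S_k$ minimizes the norm, and $\|\cdot\|_N$ is additive on the collection of all these components. They are also incompressible, since a compression would either lower the norm or produce a compressing disc for $\partial N$.

Each $V_i$ contains the orbit $c_i$. As $N$ is irreducible, it follows that $M$ is irreducible. Since $q\geq2$, its boundary is incompressible in $M$. It is also incompressible in $N\cap V$, because a meridian disc of $V_i$ meets $c_i$. By the splitting property,
\[
\|v\|_N=\|\mathbf m(v)\|_M+\|v\|_{N\cap V}.
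\]
Both terms on the right are subadditive, so both are additive on our collection. Together with \eqref{actions} this gives
\begin{equation}\label{normsum}
\sum_k\|\mathbf m(\partial u_k)\|_M=\|\mathbf m(\alpha_n-\alpha_0)\|_M\leq Cd .
\end{equation}

\subsubsection{A typical curve}
Let $\CL_k$ consist of the orbits in $\alpha_k+\alpha_{k-1}$, together with $c_i$ for each $i$ such that none of those orbits lies in $V_i$. Thus $\CL_k$ contains the ends of $u_k$, and it meets every $V_i$. Put
\[
b_k=\max\{0,-\chi(u_k)\}+\sum_{\gamma\subset\CL_k}Q(\partial u_k,\gamma).
\]

\begin{lem}\label{typical}
There is a constant $B$, independent of $d$ and $j$, with the following property. For large $d$ and $j$, some $u_k$ passes over $z_0$ and satisfies
\[
b_k\leq B,\qquad E(u_k)\leq\frac4{\varepsilon d},\qquad\|\mathbf m(\partial u_k)\|_M=0 .
\]
\end{lem}

\begin{proof}
We first show that $\sum b_k\leq Cd^2$. All terms in $b_k$ are nonnegative, by \eqref{iota}. The Euler characteristics are controlled by Proposition \ref{chain}(iii). The orbits in $\alpha_k+\alpha_{k-1}$ contribute at most
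\[
Q(\partial u_k,\alpha_k+\alpha_{k-1})=Q(\alpha_k,\alpha_k)-Q(\alpha_{k-1},\alpha_{k-1}),
\]
and these terms add up to at most $Cd^2$ by Proposition \ref{chain}(iv).

It remains to consider the added orbits. The sequence $k\mapsto Q(\alpha_k,c_i)$ is nondecreasing. If $\alpha_k$ has no orbit in $V_i$, then $Q(\alpha_k,c_i)=\sum_{l\neq i}\mathbf m_l(\alpha_k)\lk(\gamma_l,\gamma_i)$, which is at most $Cd$ in absolute value. So the increments at those $k$ for which $c_i$ was added sum to at most $2Cd$. This proves the estimate.

Now take $B=4C/\varepsilon$. Of the at least $\varepsilon d^2$ curves passing over $z_0$, at most $\varepsilon d^2/4$ violate the first condition, and at most $\varepsilon d^2/4$ violate the second. By \eqref{normsum}, and because the norm is integer valued, at most $Cd$ violate the third.
\end{proof}

Fix such a $k$, and assume that $4/(\varepsilon d)<T_0$. If $\gamma\not\subset\CL_k$, then $u_k$ has no end on $\gamma$. So the boundary of $S_k$ on the torus of $\gamma$ consists of meridians, and there are at least $\iota(u_k,\gamma)$ of them. Cap all these meridians with discs, to obtain a surface $\widehat S_k$ in the exterior of $\CL_k$. By \eqref{iota} and \eqref{euler},
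\[
\chi(\widehat S_k)\geq\chi(u_k)-\sum_{\gamma\subset\CL_k}\iota(u_k,\gamma)\geq-B .
\]
By \eqref{flux}, every component of $\widehat S_k$ has nonempty boundary, and a disc component would have action at least $T_0>E(u_k)$. Hence, for every component $S$ of $S_k$, the capped surface $\widehat S$ satisfies
\begin{equation}\label{small}
-B\leq\chi(\widehat S)\leq0,\qquad 0<\CA([S])\leq\frac4{\varepsilon d},\qquad\|\mathbf m([S])\|_M=0 .
\end{equation}
In particular, $\widehat S$ has at most $B+2$ boundary circles.

\subsubsection{Finitely many classes}

\begin{lem}\label{finite}
The vector $\mathbf m([S])$ lies in a finite subset of $\Z^q$ which is independent of $d$ and $j$.
\end{lem}

\begin{proof}
Isotope $S$ in $N$, relative to its boundary, so that it meets $\partial M$ in as few circles as possible. Since $N$ is irreducible and both surfaces are incompressible, these circles are essential in both. So no piece of $S$ in $M$ or in $N\cap V$ is a disc. As $S$ minimizes the norm, the splitting property gives $-\chi(S\cap M)=\|\mathbf m([S])\|_M=0$. Hence $S\cap M$ is a union of incompressible annuli. By minimality none of them is boundary parallel.

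Here we use our assumption on $M$. By the slope property, all circles of $S\cap\partial V_i$ have a slope which depends only on $M$ and $i$. So their winding numbers in $V_i$ are bounded in absolute value by a constant $p$ which depends only on $M$ and $V$.

Now cut $\widehat S$ along these circles. A disc piece would be a meridian disc of some $V_i$ which misses $\CL_k$. This is impossible, since $\CL_k$ contains an orbit in $V_i$ with positive winding number. So all pieces have $\chi\leq0$.

At most $B+2$ pieces meet $\partial\widehat S$. Each such piece $\Pi$ has at most $1-\chi(\Pi)$ circles on $\partial M$, so together they have at most $2B+2$ such circles. Inside $V$, these circles are homologous to $\partial\widehat S$ up to an overall sign. Therefore every entry of $\mathbf m([S])$ is at most $(2B+2)p$ in absolute value.
\end{proof}

\subsubsection{The contradiction}
Choose $\eta>0$ smaller than every nonzero value of $|\mathbf T\cdot\mathbf m|$ on the finite set of Lemma \ref{finite}. Fix a large $d$ with $4/(\varepsilon d)<\eta/2$, and let $j\to\infty$. We claim that, uniformly over the components $S$ of $S_k$,
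\begin{equation}\label{error}
\CA([S])=\mathbf T\cdot\mathbf m([S])+o(1).
\end{equation}

By Lemma \ref{approx}(i) and \eqref{small}, it suffices to bound, in terms of $d$, the degree with which a boundary circle of $\widehat S$ covers its orbit $\gamma$. The circles of $\partial S_k$ on the torus of $\gamma$ are parallel. If their total class is nonzero, then each has degree at most the coefficient of $\gamma$ in $\partial u_k$ in absolute value, and this is at most $d/T_0$. Otherwise two adjacent circles have opposite coorientations. The annulus between them is then invariant under the forward or the backward flow, so it contains a closed orbit. Hence $\gamma$ is hyperbolic, and the degree is at most two in absolute value. This proves \eqref{error}.

For large $j$, \eqref{small} and \eqref{error} give $|\mathbf T\cdot\mathbf m([S])|<\eta$. So $\mathbf T\cdot\mathbf m([S])=0$ for every component $S$ of $S_k$. Summing over the components gives $\mathbf T\cdot\mathbf m(\partial u_k)=0$. By \eqref{actions} we then have $E(u_k)=o(1)$. Since $u_k$ passes over $z_0$, this contradicts Lemma \ref{lower}.

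Therefore $M=T^2\times[0,1]$. So $q=2$, and $\gamma_1,\gamma_2$ are the cores of a genus one Heegaard splitting of $Y$. The ratio $T_1/T_2$ is irrational by Corollary \ref{two}. This proves Theorem \ref{main}. Corollary \ref{star} is the case of the standard contact sphere, where the cores of a genus one Heegaard splitting form a Hopf link.

\end{document}
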